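\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\mc}{\mathcal}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Stable singularities in the gradient flow of uniformly convex functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the gradient flow of a functional $\int F(Du)$, with $F$ real analytic, uniformly convex, and of bounded Hessian, can turn smooth data into singular maps in finite time. The gradient becomes unbounded in dimensions $n\geq 3$ and the map itself in dimensions $n\geq 5$. These dimensions are optimal, and so is the range of singular rates that we obtain. The singularities survive perturbations of the initial data, the boundary data, and the integrand. In particular, generic regularity fails in the vectorial case of Hilbert's nineteenth problem. The proof derives the nonlinear stability of a self-similar solution from a spectral gap, which we create by changing the integrand transversally to the set of gradients of that solution.
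\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $\Omega\subset\R^n$ be a smooth bounded domain and consider the functional
\[ \mc F(u):=\int_\Omega F(Du) \]
on maps $u:\Omega\to\R^m$. We call the integrand $F:\R^{m\times n}\to\R$ \emph{regular} if it is smooth and $\lambda\leq D^2F\leq\lambda^{-1}$ for some $\lambda>0$. In this case $\mc F$ has exactly one minimizer with given boundary values $g$, and it can be found by running the gradient flow
\begin{equation}\label{eq:flow}
\left\{\begin{array}{l}
\partial_t u=\Div DF(Du)\quad\mbox{in }\Omega\times(0,\infty)\\
u(\cdot,t)|_{\partial\Omega}=g,\qquad u(\cdot,0)=h.
\end{array}\right.
\end{equation}
Indeed, for $h\in H^1(\Omega)$ with trace $g$ there is a unique global weak solution, continuous in time with values in $L^2(\Omega)$, and the $L^2$ distance between two such solutions does not increase \cite{Bre73}. We also admit a flat torus as $\Omega$. Then there is no boundary condition and $H^1_0$ means $H^1$.

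Hilbert's nineteenth problem asks whether minimizers are smooth. They are if $m=1$ \cite{DeG57, Nas58} or $n\leq 2$, and in general they are not \cite{Nec77, SveYan00}. The known counterexamples are individual homogeneous maps, and they leave two basic questions open. First, can a singularity \emph{form}, that is, can a solution of Eq.~\eqref{eq:flow} with smooth data become singular in finite time? Convergence to a singular minimizer does not decide this, since the solution might stay smooth at all finite times. Second, are singular minimizers exceptional, in the sense that a small change of $g$ or $F$ restores smoothness?

We answer the first question affirmatively and the second one negatively, in every dimension $n\geq 3$. The statement uses the following notions.

\begin{definition}
For regular integrands $F,\tilde F$ and a square integrable map $v$ we set
\[ d(F,\tilde F):=\sup_X\frac{|DF(X)-D\tilde F(X)|}{1+|X|},\qquad
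\osc(v;\xi,r):=\inf_{b\in\R^m}\Big(r^{-n}\int_{B_r(\xi)}|v-b|^2\Big)^{1/2}. \]
For $\gamma<1$, we say that $v$ has a \emph{singularity of order $\gamma$} at the interior point $\xi$ if
\[ \liminf_{r\to0+}r^{-\gamma}\osc(v;\xi,r)>0. \]
\end{definition}

In every neighborhood of such a point $Dv$ is unbounded. If $\gamma<0$, so is $v$.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $2-\frac n2<\mu<1$. There exist $m\in\mathbb N$, a map $u_*\in C^\infty(\R^n\setminus\{0\},\R^m)$ homogeneous of degree $\mu$, a real analytic regular integrand $F_0$, and $\delta,M,\beta>0$ with the following properties. Let $F$ be any regular integrand with $d(F,F_0)\leq\delta$ and put $\gamma:=\mu+Md(F,F_0)$. Then $\gamma<1$, and $\gamma<0$ if $\mu<0$. Moreover:
\begin{enumerate}
\item Let $\Omega=B_1$ and $\|g-u_*\|_{H^{1/2}(\partial B_1)}\leq\delta$. Then the minimizer of $\mc F$ with boundary values $g$ has a singularity of order $\gamma$. For \emph{every} $h\in H^1(B_1)$ with trace $g$ there is a $T_h<\infty$ such that the solution $u(\cdot,t)$ of Eq.~\eqref{eq:flow} has a singularity of order $\gamma$ for all $t\geq T_h$.
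\item Let $\Omega$ be arbitrary, $g=0$, and $T>0$. There is a dense subset $\mc O$ of $H^1_0(\Omega)$, relatively open in the $L^2$ topology, such that for $h\in\mc O$ the solution $u(\cdot,t)$ of Eq.~\eqref{eq:flow} has a singularity of order $\gamma$ for all $t$ in a nonempty open subinterval of $(0,T)$.
\item If $F=F_0$, then for each of the singular maps $v$ in (1) and (2) there are a point $\xi$ and a number $c>0$ such that
\[ \osc\big(v-c\,u_*(\cdot-\xi);\xi,r\big)=O(r^{\mu+\beta})\qquad(r\to0+). \]
\end{enumerate}
If $\mu>\mu_n:=\frac12\big(n+3-\sqrt{3n^2-3}\big)$, one may take $m=\frac12n(n+1)-1$.
\end{theorem}

We comment on the scope of this result.
\begin{itemize}
\item The set $\mc O$ contains data in $C^\infty_c(\Omega)$ of arbitrarily small $H^1$ norm. By classical local theory the corresponding solutions are smooth for a short time. Since $\mu_3=3-\sqrt6<1$ and $\mu_5<0$, the gradient becomes unbounded in finite time for $(n,m)=(3,5)$, and the map itself for $(n,m)=(5,14)$. Adding dummy variables on the torus gives singularity formation for all $n\geq3$ and $m\geq5$.

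\item The dimensions cannot be lowered. By \cite{NecSve91}, weak solutions are smooth in the interior if $n\leq2$ and H\"older continuous if $n\leq4$.

\item The lower bound on $\mu$ is optimal. Minimizers and the maps $u(\cdot,t)$, $t>0$, satisfy $\Div DF(Dv)\in L^2$ and hence lie in $H^2_{\mathrm{loc}}$. The inequalities of Poincar\'e and Sobolev then give $\osc(v;\xi,r)=o(r^{2-n/2})$.

\item No symmetry is imposed on $F$, $g$, or $h$. There is also no topological obstruction to regularity, since the target is a vector space.

\item We do not describe the solution at its \emph{first} singular time, and we do not treat $2\leq m\leq4$.
\end{itemize}

\subsection{Related results}
Following De Giorgi's example with discontinuous coefficients \cite{DeG68}, Ne\v cas \cite{Nec77} found a singular minimizer for an integrand depending only on $Du$, in high dimensions. \v Sver\'ak and Yan used quadratic null Lagrangians to reach $n=3$ \cite{SveYan00} and to obtain non-Lipschitz and, for $n\geq5$, unbounded minimizers \cite{SveYan02}. Theirs is the work closest to ours. For $\mu>\mu_n$ we use their map and their null Lagrangian, but a different integrand. Mooney and Savin \cite{MooSav16} constructed a Lipschitz singular minimizer for $(n,m)=(3,2)$. See \cite{Moo22} for a survey.

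For parabolic systems, loss of regularity in finite time is known when the coefficients depend on $(x,t)$ or on $u$, see \cite{StaJohMal86, StaJoh95, Moo17, Moo21}. Nowhere smooth weak solutions for quasiconvex integrands are constructed in \cite{MulRieSve05}. None of these examples is of the form \eqref{eq:flow} with regular $F$. As far as we know, Theorem \ref{thm:main} provides the first one, and also the first open set of boundary data with singular minimizers.

In several scalar problems singularities can be perturbed away, for instance for area minimizing hypersurfaces in $\R^8$ \cite{HarSim85} and for the obstacle problem in low dimensions \cite{FigRosSer20}. Singularities of minimizing harmonic maps from a three-dimensional domain to $\S^2$ do persist \cite{HarLin89}, but they carry a degree.

\subsection{Outline of the proof}
We adopt the strategy that Biernat, Donninger, and Sch\"orkhuber \cite{BieDonSch17} developed for shrinkers of the harmonic map heat flow. One regards a self-similar solution as a fixed point of parabolic rescaling, shows that every nondecaying mode of the linearization comes from a symmetry, and removes those modes by adjusting the parameters of the solution. This requires neither a maximum principle nor a monotonicity formula, and neither is at our disposal for Eq.~\eqref{eq:flow}.

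\begin{itemize}
\item We apply this strategy to a self-similar solution that is \emph{stationary}, namely a homogeneous minimizer $u_*$. Such a solution is self-similar with respect to every final time. Its stability therefore produces a singular point at each time at which a solution has been $L^2$ close to $u_*$ for a while. Closeness in $L^2$ is easy to arrange with smooth data.

\item The gradients of $u_*$ fill out a cone $\Sigma\subset\R^{m\times n}$. The equation for $u_*$ involves only the first derivatives of the integrand on $\Sigma$, whereas the linearization involves the second derivatives. In Section \ref{sec:pre} we use this freedom to add a large multiple of a projection $P$ to the Hessian. The projection annihilates the tangent spaces of $\Sigma$ and all radial derivatives.

\item In Section \ref{sec:lin} we show that the kernel of the self-adjoint operator $(P\nabla)^*P\nabla$ on $\S^{n-1}$ consists exactly of the symmetry modes. Its spectral gap forces all other stationary solutions of the linearized equation to grow rapidly. This yields decay of the linearized flow under rescaling, modulo symmetries.

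\item Section \ref{sec:nonlin} treats the nonlinear problem. Since $u_*$ is singular, we replace the Lyapunov--Perron argument of \cite{BieDonSch17} by an iteration over scales, in the manner of Allard and Almgren \cite{AllAlm81}. At each step we readjust the position, the amplitude, and an additive constant.
\end{itemize}

\section{Preliminary constructions}\label{sec:pre}

\noindent Throughout, $n\geq3$ and $\mu\in(2-\frac n2,1)$ are fixed. We write $\omega=x/|x|$, $X:Y$ for the Euclidean product of matrices, and $e\odot f:=e\otimes f+f\otimes e$. A \emph{null Lagrangian} is a linear combination $N$ of $2\times2$ minors. We denote the associated symmetric bilinear form by $N(\cdot,\cdot)$ and recall that $\Div DN(Dv)=0$ weakly for every $v\in H^1_{\mathrm{loc}}$.

\subsection{The profile}
The map of \v Sver\'ak and Yan is
\[ U(x):=|x|^\mu\big(\omega\otimes\omega-\tfrac1nI\big). \]
It takes values in the traceless symmetric matrices, a space of dimension $\frac12n(n+1)-1$.

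\begin{proposition}\label{prop:profile}
There exist a map $u_*\in C^\infty(\R^n\setminus\{0\},\R^m)$, homogeneous of degree $\mu$ and containing $U$ among its components, a null Lagrangian $N$, and a polynomial $\ell$ such that
\begin{equation}\label{eq:ell}
N\big(Du_*(\omega),Du_*(\omega')\big)=\ell(\omega\cdot\omega'),\qquad \ell(1)>0,\qquad \ell'>0\mbox{ on }[-1,1]
\end{equation}
for all $\omega,\omega'\in\S^{n-1}$. If $\mu>\mu_n$, one may take $u_*=U$.
\end{proposition}

\begin{proof}
We write $z=\omega\cdot\omega'$. Let first $\mu>\mu_n$ and set $N(X):=X_{ijj}X_{ikk}-X_{ijk}X_{ikj}$, with summation over repeated indices. The tensor
\[ X_{ijk}=\partial_kU_{ij}(\omega)=\delta_{ik}\omega_j+\delta_{jk}\omega_i-(2-\mu)\omega_i\omega_j\omega_k-\tfrac\mu n\delta_{ij}\omega_k \]
satisfies $X_{iik}=0$, $X_{ijj}=X_{jij}=(n-1)(1+\frac\mu n)\omega_i$, and $X_{ijk}\omega'_i\omega'_j\omega'_k=(2-\frac\mu n)z-(2-\mu)z^3$. This gives
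\[ \ell(z)=\big[n^2-3n+6+2(n-3)\mu+\mu^2\big]z-(2-\mu)^2z^3. \]
On $[-1,1]$ we have $\ell'\geq\ell'(1)=n^2-3n-6+2(n+3)\mu-2\mu^2$, which is positive for $\mu_n<\mu<1$. Since $\ell$ is odd, $\ell(1)>0$.

Now let $\mu$ be arbitrary. Put $\mc D_\sigma:=(1-z^2)\partial_z+\sigma z$ and
\[ \mc M:=(n-1+\mu)(n-2+\mu)-\mc D_\mu\mc D_{\mu-1}. \]
Given a polynomial $p$, consider the vector-valued kernel
\[ W(x,x'):=|x|^\mu|x'|^{\mu-1}\big[(n-2+\mu)p(z)\,\omega-(\mc D_{\mu-1}p)(z)\,\omega'\big]. \]
The identities $\Div_x(|x|^\sigma p(z)\omega)=(n-1+\sigma)|x|^{\sigma-1}p(z)$ and $\Div_x(|x|^\sigma p(z)\omega')=|x|^{\sigma-1}\mc D_\sigma p(z)$, and their analogues in $x'$, show that
\[ \Div_{x'}W=0,\qquad \Div_xW=(|x||x'|)^{\mu-1}\mc Mp(z). \]
Write $W$ as a finite sum $\sum_iv^i(x)G^i(x')$ with linearly independent functions $v^i$ of degree $\mu$ and vector fields $G^i$ of degree $\mu-1$. Then $\Div G^i=0$ away from the origin, and therefore
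\[ G^i_j=\partial_kw^i_{jk},\qquad w^i_{jk}:=\frac{x_kG^i_j-x_jG^i_k}{n-2+\mu}. \]
Let $u_*:=(U,v,w)$, where each $w^i$ is regarded as a map into the antisymmetric matrices. By antisymmetry, $N:=\partial_jv^i\,\partial_kw^i_{jk}$ is a null Lagrangian. It satisfies the identity in \eqref{eq:ell} with $\ell=\mc Mp$. It remains to find $p$ such that $\mc Mp$ is close to the function $z$ in $C^1([-1,1])$. As polynomials are dense in $C^3([-1,1])$, a smooth $p$ will do.

For $j=0,1$ we have
\[ \mc M(1\mp z)^j=(n-1+2j)(n-2+2\mu-2j)(1\mp z)^j+O\big((1\mp z)^{j+1}\big), \]
and the leading coefficient is positive because $\mu>2-\frac n2$. Thus $\mc M$ acts invertibly on $1$-jets at $z=\pm1$, and there is a polynomial $p_0$ such that $q:=z-\mc Mp_0$ is divisible by $(1-z^2)^2$. The substitution $z=\tanh\tau$, $p_1=(\cosh\tau)^{1/2-\mu}\psi$ turns the equation $\mc Mp_1=q$ into
\[ -\psi''+\big(k^2+\tfrac14\cosh^{-2}\tau\big)\psi=(\cosh\tau)^{\mu-1/2}q(\tanh\tau),\qquad k:=n-\tfrac32+\mu. \]
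Choose $2<\sigma<\min\{4,n-2+2\mu\}$. Then $k':=\sigma+\frac12-\mu$ lies in $(0,k)$, and the right-hand side and its derivatives are $O(e^{-k'|\tau|})$. The Green function of the operator on the left lies between $0$ and $\frac1{2k}e^{-k|\tau-\tau'|}$. Hence there is a solution $\psi=O(e^{-k'|\tau|})$, and by the equation its derivatives obey the same bound. In other words, $p_1$ and its $\tau$-derivatives are $O(e^{-\sigma|\tau|})$.

Let $\chi\in C^\infty_c(\R)$ equal $1$ on $[-1,1]$ and set $p:=p_0+\chi(\tau/R)p_1\in C^\infty([-1,1])$. Since $\partial_z=\cosh^2\tau\,\partial_\tau$, we obtain $\|\mc Mp-z\|_{C^1([-1,1])}\lesssim e^{(2-\sigma)R}$, which tends to zero as $R\to\infty$.
\end{proof}

Note that $u_*\in H^2_{\mathrm{loc}}(\R^n)$. Consider the cone
\[ \Sigma:=\{sDu_*(\omega):s\geq0,\ \omega\in\S^{n-1}\}=\{0\}\cup\{Du_*(x):x\neq0\}. \]
For $Y=sDu_*(\omega)$ and $Y'=s'Du_*(\omega')$, Eq.~\eqref{eq:ell} yields
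\[ N(Y-Y')=(s-s')^2\ell(1)+2ss'\big[\ell(1)-\ell(\omega\cdot\omega')\big]\gtrsim|s\omega-s'\omega'|^2. \]
So the Lipschitz map $s\omega\mapsto sDu_*(\omega)$ is bi-Lipschitz, $\Sigma\setminus\{0\}$ is a smooth embedded manifold, and there is a $\kappa>0$ with
\begin{equation}\label{eq:sep}
N(Y-Y')\geq2\kappa|Y-Y'|^2\qquad\mbox{for all }Y,Y'\in\Sigma.
\end{equation}
As $\mu\neq1$, the tangent space of $\Sigma$ at $Du_*(x)$ is $\mc T_\omega:=\{D\partial_\xi u_*(\omega):\xi\in\R^n\}$.

\begin{definition}
We denote by $P(\omega)$ the orthogonal projection in $\R^{m\times n}$ with kernel $\mc T_\omega+\R^m\otimes\omega$. The space of \emph{symmetry modes} is
\[ \mc J:=\{b+\partial_\xi u_*+c\,u_*:\ b\in\R^m,\ \xi\in\R^n,\ c\in\R\}\subset H^1_{\mathrm{loc}}(\R^n). \]
\end{definition}

The space $\mc J$ is invariant under dilations, and $D\nu(x)\in\mc T_\omega$ for all $\nu\in\mc J$ and $x\neq0$.

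\begin{lemma}\label{lem:free}
Let $\omega\in\S^{n-1}$.
\begin{enumerate}
\item If $S$ is symmetric, $\omega\cdot S\omega=0$, and $S_{jk}\partial_j\partial_ku_*(\omega)=0$, then $S=0$.
\item The sum $\mc T_\omega+\R^m\otimes\omega$ is direct, so that $P$ is smooth. Furthermore, $P(\omega)(b\otimes e)\neq0$ whenever $b\neq0$ and $0\neq e\perp\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S=S'+\omega\odot f$ with $S'\omega=0$ and $f\perp\omega$. Then
\[ 0=S_{jk}\partial_j\partial_kU(\omega)=2S'+(\operatorname{tr}S')\big[(\mu-2)\omega\otimes\omega-\tfrac\mu nI\big]+2(\mu-1)\,\omega\odot f. \]
The $\omega\otimes\omega$ component gives $\operatorname{tr}S'=0$, since $\mu-2-\frac\mu n<0$. It follows that $S'=0$ and $f=0$.

For (2), suppose $D\partial_\xi u_*(\omega)=b\otimes e+b'\otimes\omega$ with $e\perp\omega$. As $n\geq3$, there is a unit vector $f$ orthogonal to $e$ and $\omega$. Then $\partial_f\partial_\xi u_*(\omega)=0$, and (1) gives $\xi\odot f=0$. Hence $\xi=0$, $b'=0$, and $b\otimes e=0$. Both assertions follow.
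\end{proof}

\subsection{The integrand}
The passage from \eqref{eq:sep} to a convex integrand follows \cite{SveYan00, SveYan02}. The new element is the term $KP$ in the Hessian.

\begin{proposition}\label{prop:F}
There is a smooth family $A_0(\omega)$, $\omega\in\S^{n-1}$, of positive definite symmetric operators on $\R^{m\times n}$ with the following property. For every $K\geq0$ there exists a function $F_*$ on $\R^{m\times n}$, homogeneous of degree $2$ and smooth away from $0$, such that $\frac\kappa2\leq D^2F_*\leq C_K$ and
\begin{equation}\label{eq:jets}
DF_*=DN\mbox{ on }\Sigma,\qquad D^2F_*(Du_*(x))=A(\omega):=A_0(\omega)+KP(\omega).
\end{equation}
\end{proposition}

\begin{proof}
Let $N_\kappa:=N-\kappa|\cdot|^2$ and
\[ H(X):=\sup_{Y\in\Sigma}\big[N(Y)+DN(Y):(X-Y)+\kappa|X-Y|^2\big]=N(X)-\inf_{Y\in\Sigma}N_\kappa(X-Y). \]
By \eqref{eq:sep} with $Y'=0$, the infimum is attained, and only at points with $|Y|\lesssim|X|$. The function $H$ is homogeneous of degree $2$, and $H-\kappa|\cdot|^2$ is convex, being a supremum of affine functions. If $X\in\Sigma\setminus\{0\}$, then $N_\kappa(X-Y)\geq\kappa|X-Y|^2$ for $Y\in\Sigma$, so $Y=X$ is the only minimum point and it is nondegenerate. By compactness and the implicit function theorem, the minimum point is unique and depends smoothly on $X$ in an open conical neighborhood $\mc V$ of $\Sigma\setminus\{0\}$. Thus $H$ is smooth on $\mc V$ and $DH=DN$ on $\Sigma\setminus\{0\}$. We shrink $\mc V$ so that the nearest point projection $\pi:\mc V\to\Sigma\setminus\{0\}$ is smooth. We also fix a smooth cut-off $\chi$ on $\R^{m\times n}\setminus\{0\}$ that is homogeneous of degree $0$, supported in $\mc V$, and equal to $1$ near $\Sigma\setminus\{0\}$.

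Let $\rho$ be a smooth, compactly supported probability density on the space of linear maps $S$ of $\R^{m\times n}$ to itself, and put
\[ H_\epsilon(X):=\int H(X+\epsilon SX)\rho(S)\,\d S. \]
This function is homogeneous of degree $2$. It is smooth away from $0$ because $S\mapsto SX$ is surjective for $X\neq0$. For small $\epsilon$ we have $D^2H_\epsilon\geq\frac32\kappa$, and $H_\epsilon\to H$ in $C^2_{\mathrm{loc}}(\mc V)$. We may therefore fix $\epsilon$ such that $\tilde H:=H_\epsilon+\chi(H-H_\epsilon)$ satisfies $D^2\tilde H\geq\kappa$. We set $A_0(\omega):=D^2\tilde H(Du_*(\omega))$. So far nothing depends on $K$.

Regard $P$ as a function on $\Sigma\setminus\{0\}$ that is constant along rays. For $\varepsilon\in(0,1)$ define
\begin{align*}
\Psi(X)&:=\sqrt K\,\chi(X)|X|\,P(\pi(X))\big(X-\pi(X)\big),\\
F_*(X)&:=\tilde H(X)+\varepsilon\sqrt{\varepsilon^2|X|^4+|\Psi(X)|^2}-\varepsilon^2|X|^2.
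\end{align*}
Away from $0$, the map $\Phi(X):=(\varepsilon|X|^2,\Psi(X))$ is smooth and nonzero, and its second derivatives are bounded independently of $\varepsilon$. Convexity of the norm gives $D^2|\Phi|\geq\frac{\Phi}{|\Phi|}\cdot D^2\Phi\geq-C_K$. Hence $D^2F_*\geq\frac\kappa2$ for a suitably small $\varepsilon=\varepsilon(K)$. The upper bound follows from homogeneity. Finally, near a point $Y\in\Sigma\setminus\{0\}$,
\[ F_*(X)-\tilde H(X)=\frac{|\Psi(X)|^2}{2|X|^2}+O(|\Psi(X)|^4). \]
Here $\Psi(Y)=0$, and $D\Psi(Y)=\sqrt K|Y|P(Y)$ because $P$ annihilates the tangent space. This proves \eqref{eq:jets}.
\end{proof}

In particular, $DF_*$ is Lipschitz and strongly monotone, and $\Div DF_*(Du_*)=0$ weakly in $\R^n$.

\section{The linearized evolution}\label{sec:lin}

\noindent Linearizing the flow of $F_*$ at $u_*$ leads to
\begin{equation}\label{eq:lin}
\partial_t\phi=\mc L\phi,\qquad \mc L\phi:=\Div\big(A(\omega)D\phi\big).
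\end{equation}
Differentiating the first identity in \eqref{eq:jets} along $\Sigma$ shows that $A(\omega)Z=DN(Z)$ for $Z\in\mc T_\omega$. Consequently, $\mc L\nu=0$ weakly in $\R^n$ for all $\nu\in\mc J$. By uniqueness for the Dirichlet problem, an element of $\mc J$ is determined by its restriction to any sphere $\partial B_r$.

\subsection{The spectral gap on the sphere}
For $\phi:\S^{n-1}\to\R^m$ we view the tangential derivative $\nabla\phi$ as an $m\times n$ matrix that annihilates $\omega$.

\begin{proposition}\label{prop:gap}
The kernel of $P\nabla$ on $H^1(\S^{n-1},\R^m)$ is $\mc J|_{\S^{n-1}}$, and
\[ \inf_{\nu\in\mc J}\|\phi-\nu\|_{H^1(\S^{n-1})}\lesssim\|P\nabla\phi\|_{L^2(\S^{n-1})} \]
for all $\phi\in H^1(\S^{n-1},\R^m)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:free}, $P\nabla$ has injective symbol. Thus $(P\nabla)^*P\nabla$ is a nonnegative self-adjoint elliptic operator on a closed manifold. Its spectrum is discrete and its kernel consists of smooth maps. In view of G\aa rding's inequality, we only have to identify this kernel. It contains $\mc J|_{\S^{n-1}}$ by the definition of $P$.

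Conversely, let $P\nabla\phi=0$. By Lemma \ref{lem:free} there is a smooth $\xi:\S^{n-1}\to\R^n$ with $\d\phi=\xi_k\,\d(\partial_ku_*)$ on $\S^{n-1}$. Taking the exterior derivative, we find
\[ D^2u_*(\partial_e\xi,f)=D^2u_*(\partial_f\xi,e) \]
for all tangent vectors $e,f$. The first part of Lemma \ref{lem:free} yields $\partial_e\xi\odot f=\partial_f\xi\odot e$. This is an identity between products of linear forms. For linearly independent $e,f$, unique factorization gives $\partial_e\xi=\lambda e$ and $\partial_f\xi=\lambda f$ with a common factor $\lambda$. Since $n-1\geq2$, we conclude that $\d\xi=\lambda\,\d\omega$ for a smooth function $\lambda$. Another exterior derivative gives $(\partial_e\lambda)f=(\partial_f\lambda)e$, so $\lambda$ is constant and $\xi=\xi_0+\lambda\omega$. By homogeneity, $\omega_k\,\d(\partial_ku_*)=(\mu-1)\,\d u_*$. Therefore $\phi-\partial_{\xi_0}u_*-\lambda(\mu-1)u_*$ is constant.
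\end{proof}

\subsection{Growth of stationary solutions}
The next lemma is the reason for choosing $P$ blind to radial derivatives.

\begin{lemma}\label{lem:annulus}
There is a constant $C_0$, \emph{independent of $K$}, such that every weak solution $\phi\in H^1_{\mathrm{loc}}(\R^n)$ of $\mc L\phi=0$ satisfies
\[ \frac K{C_0}\int_{B_1}|PD\phi|^2\leq\inf_{\nu\in\mc J}\int_{B_2\setminus B_1}|\phi-\nu|^2\leq C_0\int_{B_2\setminus B_1}|PD\phi|^2. \]
\end{lemma}

\begin{proof}
All implicit constants in this proof are independent of $K$. We use repeatedly that $A(b\otimes\omega)=A_0(b\otimes\omega)$.

Let $\psi=\phi-\nu$ with $\nu\in\mc J$, and let $\chi=\chi(|x|)$ be a cut-off between $B_1$ and $B_2$. Testing the equation with $\chi^2\psi$ and applying the Cauchy--Schwarz inequality for the form $A$ gives
\[ \int\chi^2AD\psi:D\psi\leq4\int(\chi')^2A_0(\psi\otimes\omega):(\psi\otimes\omega)\lesssim\int_{B_2\setminus B_1}|\psi|^2. \]
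As $PD\psi=PD\phi$, this proves the first inequality.

For the second one, note that $\phi$ is smooth away from the origin. For $r\in[1,2]$ set
\begin{align*}
(\psi|\nu)_r&:=\int_{\partial B_r}A_0(\psi\otimes\omega):(\nu\otimes\omega),\\
[\psi,\nu]_r&:=\int_{\partial B_r}\big[A_0D\psi:(\nu\otimes\omega)-A_0D\nu:(\psi\otimes\omega)\big].
\end{align*}
If $\psi,\nu\in H^1_{\mathrm{loc}}(\R^n)$ both lie in the kernel of $\mc L$, then $[\psi,\nu]_r=0$. To see this, test the two equations with $\chi\nu$ and $\chi\psi$, where $\chi$ is any radial cut-off that is constant near $0$. Subtraction gives $\int\chi'(r)[\psi,\nu]_r\,\d r=0$.

Fix a basis $(\nu_i)$ of $\mc J$ and decompose
\[ \phi(x)=\sum_ic_i(|x|)\nu_i(x)+\psi(x),\qquad(\psi|\nu_j)_r=0\quad\mbox{for all }j\mbox{ and }r\in[1,2]. \]
The Gram matrix $(\nu_i|\nu_j)_r$ is uniformly invertible, so the $c_i$ are smooth. Proposition \ref{prop:gap} implies
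\begin{equation}\label{eq:psi}
\|\psi\|_{H^1(\partial B_r)}\lesssim\|PD\phi\|_{L^2(\partial B_r)}.
\end{equation}
From $[\phi,\nu_j]_r=[\nu_i,\nu_j]_r=0$ we obtain
\[ \sum_ic_i'(r)(\nu_i|\nu_j)_r=-[\psi,\nu_j]_r=-(\partial_r\psi|\nu_j)_r+O\big(\|\psi\|_{H^1(\partial B_r)}\big). \]
Differentiating the orthogonality condition shows that $|(\partial_r\psi|\nu_j)_r|\lesssim\|\psi\|_{L^2(\partial B_r)}$. Hence $|c_i'(r)|\lesssim\|PD\phi\|_{L^2(\partial B_r)}$. Together with \eqref{eq:psi}, this proves the second inequality with $\nu=\sum_ic_i(1)\nu_i$.
\end{proof}

We now fix $K:=2^{n+3}C_0^2$ and the corresponding $F_*$. From here on, constants may depend on $K$.

\begin{corollary}\label{cor:liouville}
Let $\phi\in H^1_{\mathrm{loc}}(\R^n)$ solve $\mc L\phi=0$ and assume $\inf_{\nu\in\mc J}\int_{B_R}|\phi-\nu|^2\lesssim R^{n+4}$ for $R\geq1$. Then $\phi\in\mc J$.
\end{corollary}

\begin{proof}
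Let $E(R):=\int_{B_R}|PD\phi|^2$. Lemma \ref{lem:annulus}, applied to $\phi(R\,\cdot)$, gives both $E(R)\lesssim R^{n+2}$ for $R\geq1$ and $E(2R)\geq2^{n+3}E(R)$. Thus $E\equiv0$. By the same lemma, $\phi$ agrees with an element of $\mc J$ on $B_{2R}\setminus B_R$, and hence on $B_{2R}$ by uniqueness for the Dirichlet problem. This element does not depend on $R$.
\end{proof}

\subsection{Decay of the linearized flow}
We write
\[ Q_r:=B_r\times(-r^2,0),\qquad\|w\|_r:=\Big(r^{-n-2}\int_{Q_r}|w|^2\Big)^{1/2}. \]
Weak solutions on $Q_r$ are taken in $L^2((-r^2,0),H^1(B_r))$. They are continuous in time, up to $t=0$, with values in $L^2_{\mathrm{loc}}(B_r)$.

We recall the energy estimate. Suppose that $\partial_tw=\Div(\tilde ADw+f)$ in $Q_1$, where $\tilde A$ is measurable and obeys the same bounds as $D^2F_*$, and $|f|\leq f_0+\frac\kappa4|Dw|$ with $f_0\in L^2(Q_1)$. Testing with $\zeta^2w$, for a compactly supported Lipschitz function $\zeta=\zeta(x)$, gives
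\begin{equation}\label{eq:energy}
\frac{\d}{\d t}\int\zeta^2|w|^2+\frac\kappa4\int\zeta^2|Dw|^2\lesssim\int|D\zeta|^2|w|^2+\int\zeta^2f_0^2.
\end{equation}
With an additional cut-off in time we get, for $\rho<1$,
\begin{equation}\label{eq:cacc}
\sup_{-\rho^2\leq t\leq0}\int_{B_\rho}|w(\cdot,t)|^2+\int_{Q_\rho}|Dw|^2\leq C_\rho\int_{Q_1}\big(|w|^2+f_0^2\big).
\end{equation}
By the Aubin--Lions lemma, a sequence of such solutions for which the right-hand side is bounded is precompact in $L^2(Q_\rho)$.

In the next lemma we use that ancient solutions of polynomial growth are polynomials in time, cf.~\cite{LinZha19, ColMin21}.

\begin{lemma}\label{lem:ancient}
Let $\phi$ solve Eq.~\eqref{eq:lin} on every $Q_R$ and assume $\inf_{\nu\in\mc J}\|\phi-\nu\|_R\lesssim R^{\mu+3/4}$ for $R\geq1$. Then $\phi$ is independent of $t$ and belongs to $\mc J$.
\end{lemma}

\begin{proof}
The coefficients are symmetric and independent of $t$. For any solution $\psi$ we may therefore mollify in time, test with $\partial_t\psi$ times the square of a cut-off, and use \eqref{eq:cacc}. This shows that $\partial_t\psi$ is again a solution and that $\|\partial_t\psi\|_R\lesssim R^{-2}\|\psi\|_{2R}$. Iterating this for $\psi=\phi-\nu$ yields
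\[ \|\partial_t^k\phi\|_R\leq C_kR^{\mu+3/4-2k}\qquad(k\geq1,\ R\geq1). \]
Letting $R\to\infty$, we see that $\partial_t^k\phi=0$ for large $k$. Suppose the degree $k$ of $\phi$ in $t$ is positive. Then $\partial_t^k\phi$ is a nonzero stationary solution with $\|\partial_t^k\phi\|_R\lesssim R^{\mu-5/4}$, and it lies in $\mc J$ by Corollary \ref{cor:liouville}. However, a nonzero $\nu\in\mc J$ is a sum of homogeneous maps of degrees at least $\mu-1$, so $\|\nu\|_R\gtrsim R^{\mu-1}$ for $R\geq1$. This is a contradiction. Thus $\phi$ is stationary and Corollary \ref{cor:liouville} applies to it.
\end{proof}

A scaling argument in the style of \cite{Sim97} now gives the main linear estimate. In the similarity time $s=-2\log r$, it says that perturbations of $u_*$ decay like $e^{-3s/8}$ modulo symmetry modes.

\begin{theorem}\label{thm:lin}
Every solution $\phi$ of Eq.~\eqref{eq:lin} on $Q_1$ satisfies
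\[ \inf_{\nu\in\mc J}\|\phi-\nu\|_r\lesssim r^{\mu+3/4}\|\phi\|_1 \]
for all $r\in(0,1]$.
\end{theorem}

\begin{proof}
Let $\sigma=\mu+\frac34$. If the claim is false, there are solutions $\phi_j$ with $\|\phi_j\|_1=1$ and radii $\rho_j\in(0,1]$ such that
\[ e_j(r):=r^{-\sigma}\inf_{\nu\in\mc J}\|\phi_j-\nu\|_r \]
satisfies $e_j(\rho_j)\to\infty$. Pick $r_j\in[\rho_j,1]$ with $2e_j(r_j)\geq\sup_{[\rho_j,1]}e_j$. Since $e_j(r)\leq r^{-\sigma-1-n/2}$, we have $r_j\to0$. Let $\nu_j$ realize the infimum at $r=r_j$ and set
\[ \psi_j(x,t):=\frac{(\phi_j-\nu_j)(r_jx,r_j^2t)}{r_j^\sigma e_j(r_j)}. \]
These maps solve Eq.~\eqref{eq:lin}, have $\|\psi_j\|_1=1$, are orthogonal to $\mc J$ in $L^2(Q_1)$, and satisfy $\inf_\nu\|\psi_j-\nu\|_R\leq2R^\sigma$ for $1\leq R\leq1/r_j$. For fixed $R$, the optimal $\nu$ is bounded in $L^2(Q_1)$ uniformly in $j$. As $\dim\mc J<\infty$, it is bounded in $L^2(Q_R)$, and so is $\psi_j$. By \eqref{eq:cacc}, a subsequence converges in every $L^2(Q_R)$ to a solution $\psi$ with the same properties. Lemma \ref{lem:ancient} gives $\psi\in\mc J$, which is impossible for a unit vector orthogonal to $\mc J$.
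\end{proof}

\section{The nonlinear evolution}\label{sec:nonlin}

\noindent To treat all integrands near $F_*$ at once, we study weak solutions of
\begin{equation}\label{eq:pert}
\partial_tu=\Div\big(DF_*(Du)+f\big)
\end{equation}
with a measurable error $f$. Since $DF_*$ is homogeneous of degree $1$, for $c,r>0$ the map
\begin{equation}\label{eq:sym}
\tilde u(x,t)=c^{-1}r^{-\mu}\big[u(\xi+rx,r^2t)-b\big]
\end{equation}
solves an equation of the same form. Both the gradient and the error get multiplied by $c^{-1}r^{1-\mu}$. The difference $w=u-u_*$ satisfies
\begin{equation}\label{eq:diff}
\partial_tw=\Div(\tilde ADw+f),\qquad\tilde A:=\int_0^1D^2F_*(Du_*+sDw)\,\d s,
\end{equation}
so the estimates \eqref{eq:energy} and \eqref{eq:cacc} are available for it.

\subsection{Adjusting the symmetry parameters}

\begin{lemma}\label{lem:step}
There exist $\theta\in(0,\frac14]$ and $C_1>0$ such that the following holds for all sufficiently small $\delta_0>0$. Let $0<\epsilon\leq\delta_0$ and let $u$ solve Eq.~\eqref{eq:pert} on $Q_1$ with
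\[ \|u-u_*\|_1\leq\epsilon,\qquad|f|\leq\delta_0\epsilon(1+|Du|). \]
Then there are $b,\xi,c$ with $|b|+|\xi|+|c-1|\leq C_1\epsilon$ such that the map \eqref{eq:sym} with $r=\theta$ satisfies $\|\tilde u-u_*\|_1\leq\theta^{1/2}\epsilon$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:lin} we can fix $\theta\leq\frac14$ with the following property. For every solution $\phi$ of Eq.~\eqref{eq:lin} on $Q_{1/2}$ with $\int_{Q_{1/2}}|\phi|^2\leq1$ there is a $\nu=b'+\partial_{\xi'}u_*+c'u_*$ such that
\begin{equation}\label{eq:theta}
\|\phi-\nu\|_\theta\leq\tfrac12\theta^{\mu+1/2}.
\end{equation}
This bounds $\|\nu\|_\theta$, so we may assume $|b'|+|\xi'|+|c'|\leq C_1$ with $C_1$ independent of $\phi$.

Suppose the assertion fails for these constants along a sequence $\delta_{0,j}\to0$, with corresponding $\epsilon_j$, $u_j$, and $f_j$. The maps $\phi_j:=(u_j-u_*)/\epsilon_j$ satisfy $\|\phi_j\|_1\leq1$ and
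\[ \partial_t\phi_j=\Div\big(\tilde A_jD\phi_j+f_j/\epsilon_j\big),\qquad|f_j|/\epsilon_j\leq\delta_{0,j}\big(1+|Du_*|+|D\phi_j|\big). \]
By \eqref{eq:cacc} we may assume that $\phi_j\to\phi$ strongly and $D\phi_j\rightharpoonup D\phi$ weakly in $L^2(Q_{1/2})$. Then $f_j/\epsilon_j\to0$ and $Du_j\to Du_*$ in $L^2(Q_{1/2})$. Recall that $Du_*$ never vanishes and that $D^2F_*$ is bounded and continuous away from $0$. Along a subsequence, $\tilde A_j$ thus converges to $A$ boundedly and almost everywhere. It follows that $\phi$ solves Eq.~\eqref{eq:lin} on $Q_{1/2}$.

Take $\nu$ as in \eqref{eq:theta} and set $b_j:=\epsilon_jb'$, $\xi_j:=-\epsilon_j\xi'$, $c_j:=1+\epsilon_jc'$. Since $u_*\in H^1_{\mathrm{loc}}$,
\[ \frac{u_j(\cdot+\xi_j,\cdot)-b_j-c_ju_*}{\epsilon_j}
=\phi_j(\cdot+\xi_j,\cdot)+\frac{u_*(\cdot+\xi_j)-u_*}{\epsilon_j}-b'-c'u_*\longrightarrow\phi-\nu \]
in $L^2(Q_\theta)$. By the homogeneity of $u_*$, the rescaled maps satisfy
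\[ \epsilon_j^{-1}\|\tilde u_j-u_*\|_1\longrightarrow\theta^{-\mu}\|\phi-\nu\|_\theta\leq\tfrac12\theta^{1/2}. \]
So the assertion does hold for large $j$, a contradiction.
\end{proof}

\subsection{Persistence of the singularity}

\begin{proposition}\label{prop:persist}
Let $\beta:=\frac12\min\{1,1-\mu\}$. There exist $\delta_0,M>0$ such that the following holds. Let $0\leq\eta\leq\delta_0^2$ and let $u$ solve Eq.~\eqref{eq:pert} on $Q_1$ with
\[ \|u-u_*\|_1\leq\delta_0,\qquad|f|\leq\delta_0^2+\eta|Du|. \]
Then there is a $\xi\in B_{1/2}$ such that $v:=u(\cdot,0)$ satisfies $\osc(v;\xi,r)\gtrsim r^{\mu+M\eta}$ for small $r$. If $\eta=0$, there is in addition a $c>0$ with $\osc(v-c\,u_*(\cdot-\xi);\xi,r)\lesssim r^{\mu+\beta}$ for small $r$.
\end{proposition}

\begin{proof}
We take $\delta_0\leq1$ so small that Lemma \ref{lem:step} applies, $\delta_0^2\leq\frac\kappa4$, and $C_1\delta_0\leq\min\{\frac18,1-\theta^\beta\}$. Set
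\[ \epsilon_k:=\max\{\theta^{k\beta}\delta_0,\ \eta/\delta_0\}\leq\delta_0. \]
Starting from $(b_0,\xi_0,c_0)=(0,0,1)$, we construct maps
\[ u_k(x,t)=c_k^{-1}\theta^{-k\mu}\big[u(\xi_k+\theta^kx,\theta^{2k}t)-b_k\big] \]
that solve Eq.~\eqref{eq:pert} on $Q_1$ with errors $f_k$, where
\begin{equation}\label{eq:ind}
\|u_k-u_*\|_1\leq\epsilon_k,\qquad|f_k|\leq\theta^{k\beta}\delta_0^2+\eta|Du_k|.
\end{equation}
Indeed, \eqref{eq:ind} implies $|f_k|\leq\delta_0\epsilon_k(1+|Du_k|)$, and we let $u_{k+1}$ be the map provided by Lemma \ref{lem:step}. The first bound propagates because $\theta^{1/2}\epsilon_k\leq\epsilon_{k+1}$. The second one propagates because the amplitude $c$ from the lemma is at least $\theta^\beta$, so that $c^{-1}\theta^{1-\mu}\leq\theta^\beta$. By construction,
\[ |\xi_{k+1}-\xi_k|\leq C_1\theta^k\epsilon_k,\qquad|c_{k+1}/c_k-1|\leq C_1\epsilon_k. \]
Hence $\xi_k$ converges to a point $\xi$ with $|\xi-\xi_k|\leq2C_1\theta^k\epsilon_k\leq\frac14\theta^k$, and
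\[ c_k\geq\exp\Big(-2C_1\sum_{j<k}\epsilon_j\Big)\gtrsim\theta^{kM\eta},\qquad M:=\frac{2C_1}{\delta_0|\log\theta|}. \]

Next, we apply \eqref{eq:cacc} to $u_k-u_*$ and obtain
\begin{equation}\label{eq:slice}
\|u_k(\cdot,0)-u_*\|_{L^2(B_{1/2})}\leq C\epsilon_k
\end{equation}
with $C$ independent of $k$ and $\delta_0$. If $\delta_0$ was chosen small enough, this gives
\[ \osc\big(u_k(\cdot,0);0,\tfrac12\big)\geq\tfrac12\osc\big(u_*;0,\tfrac12\big)>0. \]
For $k\geq2$ and $\theta^k\leq r\leq\theta^{k-1}$, the ball $B_r(\xi)$ contains $B_{\theta^k/2}(\xi_k)$. Therefore
\[ \osc(v;\xi,r)\gtrsim c_k\theta^{k\mu}\gtrsim r^{\mu+M\eta}. \]

If $\eta=0$, the $\epsilon_k$ decay geometrically, and $c_k$ converges to some $c>0$ with $c/c_k=1+O(\epsilon_k)$. Moreover, $y_k:=\theta^{-k}(\xi-\xi_k)=O(\epsilon_k)$. Since $u_*\in H^1_{\mathrm{loc}}$, we may replace $u_*$ by $(c/c_k)u_*(\cdot-y_k)$ in \eqref{eq:slice} at the cost of a larger constant. Restricting to $B_{1/4}(y_k)\subset B_{1/2}$ and scaling back yields
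\[ \osc\big(v-c\,u_*(\cdot-\xi);\xi,\tfrac14\theta^k\big)\lesssim\theta^{k(\mu+\beta)}, \]
which implies the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We take $m$ and $u_*$ from Proposition \ref{prop:profile}, and $\delta_0,M,\beta$ from Proposition \ref{prop:persist}. Let $F_0$ be the convolution of $F_*$ with a Gaussian. It is real analytic and obeys the same Hessian bounds as $F_*$. Since $DF_*$ is Lipschitz, a sufficiently narrow Gaussian gives $|DF_0-DF_*|\leq\delta$, where $\delta\leq\frac12\delta_0^2$ is a small constant. We require $\mu+M\delta<1$, and $\mu+M\delta<0$ if $\mu<0$. Two more conditions on $\delta$, which depend only on $F_*$, $u_*$, and $\delta_0$, appear below.

Let $\eta:=d(F,F_0)\leq\delta$. Every weak solution of $\partial_tu=\Div DF(Du)$ solves Eq.~\eqref{eq:pert} with
\begin{equation}\label{eq:f}
|f|=|DF(Du)-DF_*(Du)|\leq2\delta+\eta|Du|\leq\delta_0^2+\eta|Du|.
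\end{equation}
To apply Proposition \ref{prop:persist}, we thus only need closeness to $u_*$ on a suitable cylinder.

We begin with (1). Let $v$ be the minimizer and choose an extension $\tilde g$ of $g$ with $\|\tilde g-u_*\|_{H^1(B_1)}\lesssim\delta$. Testing the equations for $v$ and $u_*$ with $v-\tilde g\in H^1_0(B_1)$ gives
\begin{align*}
\frac\kappa2\int|D(v-u_*)|^2&\leq\int\big[DF_*(Dv)-DF_*(Du_*)\big]:D(\tilde g-u_*)-\int f:D(v-\tilde g)\\
&\lesssim\delta\big(1+\|D(v-u_*)\|_{L^2}\big)\big(\delta+\|D(v-u_*)\|_{L^2}\big).
\end{align*}
For small $\delta$, this and Poincar\'e's inequality imply $\|v-u_*\|_{L^2(B_1)}\leq C\delta\leq\frac12\delta_0$. Proposition \ref{prop:persist}, applied to the stationary solution $v$, shows that $v$ has a singularity of order $\gamma$. Now let $u$ solve Eq.~\eqref{eq:flow}. Testing the equation for $u-v$ with $u-v$, we find
\[ \|u(\cdot,t)-v\|_{L^2(B_1)}\leq e^{-c_Ft}\|h-v\|_{L^2(B_1)} \]
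for some $c_F>0$. Hence there is a $T_h$ such that $\|u(\cdot,t_0+\cdot)-u_*\|_1\leq\delta_0$ for all $t_0\geq T_h$. By Proposition \ref{prop:persist}, $u(\cdot,t_0)$ has a singularity of order $\gamma$.

For (2), we may assume $0\in\Omega$. Let $h_0\in C^\infty_c(\Omega)$, let $\chi$ be a cut-off between $B_1$ and $B_2$, and set
\[ h_1:=h_0+\chi(\cdot/\rho)(u_*-h_0). \]
Then $\|h_1-h_0\|_{H^1}^2\lesssim\rho^{n-2}+\rho^{n-2+2\mu}\to0$ as $\rho\to0$, so data of this form are dense in $H^1_0(\Omega)$. It suffices to show that each of them has an $L^2$ neighborhood on which the conclusion holds. The union of these neighborhoods is then the set $\mc O$.

Fix $h_1$ and let $u$ be the corresponding solution. On $B_\rho$, the map $w=u-u_*$ solves Eq.~\eqref{eq:diff}, vanishes at $t=0$, and is bounded in $L^2$ uniformly in time. For $r<\rho/2$ we use \eqref{eq:energy} with $\zeta(x)=\chi(2x/\rho)e^{-|x|/r}$ and $f_0=1+\eta|Du_*|$. This gives
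\[ \frac{\d}{\d t}\int\zeta^2|w|^2\leq\frac C{r^2}\int\zeta^2|w|^2+Cr^n+C\eta^2r^{n+2\mu-2}+C'e^{-\rho/r}, \]
where $C$ depends only on $F_*$ and $u_*$, and $C'$ is independent of $r$. By Gronwall's inequality,
\[ \sup_{0\leq t\leq2r^2}r^{-n-2\mu}\int_{B_r}|u(\cdot,t)-u_*|^2\leq C\eta^2+o(1)\qquad(r\to0+). \]
If $\delta$ is small enough, we can fix $r\leq1$ such that $2r^2<T$ and the left-hand side is at most $\frac14\delta_0^2$. The flow is a contraction in $L^2$. The same quantity is therefore at most $\delta_0^2$ for every solution $u$ whose data satisfy $\|h-h_1\|_{L^2(\Omega)}<\frac12\delta_0r^{\mu+n/2}$. For such $u$ and any $t_0\in(r^2,2r^2)$, the map
\[ (x,t)\mapsto r^{-\mu}u(rx,t_0+r^2t) \]
is within $\delta_0$ of $u_*$ in $L^2(Q_1)$. Its error still obeys the bound \eqref{eq:f}, since $r^{1-\mu}\leq1$. By Proposition \ref{prop:persist}, $u(\cdot,t_0)$ has a singularity of order $\gamma$.

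Finally, (3) is the case $\eta=0$ of Proposition \ref{prop:persist}. \qed

\end{document}
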